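\documentclass[11pt,a4paper,twoside]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\Mass}{{\mathbf M}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cH}{{\mathcal H}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Regularity of calibrations in higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We show that in every degree $2\le k\le n-2$ a smooth, uniquely mass-minimizing submanifold of a closed $n$-manifold may have no continuous calibration, whereas for a generic metric every connected calibrated submanifold has a smooth one. We deduce that a conjecture of De Lellis on non-calibrated minimizers is false.
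\end{abstract}
\maketitle

\section{Introduction}
Our aim is to find out how much of the regularity theory of critical subsolutions of the Hamilton-Jacobi equation survives when curves are replaced by submanifolds, and subsolutions by calibrations.

Throughout, $M$ is a closed, connected, oriented manifold of dimension $n$. Metrics are smooth, and the space of metrics carries the $C^\infty$ topology. The comass of a $k$-form at a point is its largest value on a unit simple $k$-vector. By a \emph{calibration} we mean a bounded measurable $k$-form, closed in the sense of distributions, whose comass is at most one almost everywhere. A \emph{cycle} is a closed $k$-current $T$ with real coefficients and finite mass $\Mass(T)$. We call it \emph{minimizing} if it has least mass in its real homology class, and we say that a calibration $\omega$ \emph{calibrates} it if
\[
\langle[\omega],[T]\rangle=\Mass(T).
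\]
For a continuous form and an oriented submanifold this is the usual condition of \cite{HL}: the form restricts to the volume form. The basic existence result is in Section 4 of \cite{Fe}.

\begin{theorem}[Federer]
Every real cohomology class contains a bounded measurable form of least comass. A cycle is minimizing if and only if it is calibrated.
\end{theorem}

The proof uses the Hahn-Banach theorem and gives no regularity, so one would like to know whether the form can be chosen continuous. In degree one it can. There a calibration is a form $c+du$, where $u$ is a subsolution of the equation $|c+du|=1$. Fathi and Siconolfi \cite{FS} proved that $u$ can be taken $C^1$. Bernard improved this to $C^{1,1}$, and to $C^\infty$ when the Aubry set is a finite union of hyperbolic periodic orbits \cite{Be1,Be2}. Massart \cite{Ma} extended the $C^1$ theorem to time-periodic systems. He constructs a potential $W$ which vanishes exactly on the Aubry set and can be subtracted from the Lagrangian without moving the critical value. The modified problem yields subsolutions that are strict off the Aubry set, and strictness leaves room for smoothing.

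In higher degree, continuity is a hypothesis in the work of Bangert and Cui \cite{BC}, and the lack of an existence theorem is one of the difficulties met in \cite{Ba1,Ba2}. Freedman asked (see \cite{Li}) what the best regularity of a calibration is when there is a smooth minimizing hypersurface, and the question makes sense in every codimension. The obstructions known to us have two sources. First, a submanifold may minimize among integral cycles but not among real ones (\cite{Fe}, 5.11, and \cite{Li}; compare the appendix of \cite{FH}). It then has no calibration at all. Second, singular minimizers may force calibrations to be irregular; see \cite{Li} for hypersurfaces in dimension $n\ge 8$, and \cite{Z2,Z3} for cones of higher codimension.

Neither obstruction is present in our first result. It shows that the Fathi-Siconolfi theorem fails in every intermediate degree, starting with surfaces in four-manifolds.

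\begin{theorem}\label{analytic}
Let $2\le k\le n-2$ and $o\in S^{n-k}$. There are real-analytic metrics on $\T^k\times S^{n-k}$, arbitrarily close to the product metric, such that $\Sigma=\T^k\times\{o\}$ is totally geodesic and is the only minimizing cycle in its real homology class, but no continuous form calibrates $\Sigma$. If $n=4$, then $\Sigma$ has exactly one calibration.
\end{theorem}

In particular some class in $H^k(\T^k\times S^{n-k},\R)$ has no continuous representative of least comass. The phenomenon is not tied to this manifold, and for smooth metrics it can be much worse.

\begin{theorem}\label{wild}
Let $2\le k\le n-2$, and let $h\in H_k(M,\Z)$ be a non-torsion class represented by a closed oriented submanifold with trivial normal bundle. Then there are a metric on $M$ and a connected submanifold $\Sigma$ in the class $h$ such that $\Sigma$ is the only minimizing cycle in its real homology class, and no calibration of $\Sigma$ is continuous, or belongs to $W^{s,1}$ for any $s>0$.
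\end{theorem}

If $n-k$ is odd or $2k<n$, every integral class has a nonzero multiple with such a representative (\cite{Th}, Chapter II). In these degrees the theorem therefore applies to every $M$ with $H_k(M,\R)\neq0$.

On the other hand, an arbitrarily small potential removes the irregularity.

\begin{theorem}\label{smooth}
Let $\Sigma\subset M$ be a closed, connected, oriented submanifold of dimension $0<k<n$ which is minimizing for a metric $g$. Let $W$ be a smooth function lying between two positive multiples of $\dist(\cdot,\Sigma)^2$. Then, for the metric
\[
g_W=(1+W)^{2/k}g,
\]
$\Sigma$ is calibrated by a smooth form. Moreover, for every metric close enough to $g_W$, the class of $\Sigma$ contains a unique minimizing cycle. It is a submanifold isotopic to $\Sigma$, and it is calibrated by a smooth form.
\end{theorem}

Read backwards, this is Massart's principle in degree $k$: if $\Sigma$ remains minimizing when such a potential is subtracted from the volume integrand, then it has a smooth calibration. The theorem says nothing about singular minimizers.

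\begin{corollary}\label{generic}
For a residual set of metrics on $M$, every closed, connected, oriented submanifold which has a calibration has a smooth one.
\end{corollary}

Liu \cite{Li} proved that in codimension at least two, the metrics for which no area-minimizing integral current in a given class can be calibrated form a non-empty open set. He records a conjecture of De Lellis that this set is dense. In the $C^\infty$ topology it is not.

\begin{corollary}\label{delellis}
Let $h\in H_k(M,\Z)$, $0<k<n$, be a non-torsion class represented by a closed, connected, oriented submanifold. There is a non-empty open set of metrics for which the area-minimizer in $h$ is unique and is calibrated by a smooth form.
\end{corollary}

Theorems \ref{analytic} and \ref{wild} are proved in Section \ref{sec_disc}. The metrics are modelled on Ma\~n\'e's Lagrangians $|v-Y(x)|^2$ (\cite{Mn}), for a vector field all of whose orbits are homoclinic to one point. The Mather set is then $\Sigma$, while the Aubry set has interior points, at which part of the calibration is forced and can be prescribed. Enlarging the metric by a potential, as in \cite{Z1}, transplants the model to other manifolds.

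Theorem \ref{smooth} and its corollaries are proved in Section \ref{sec_smooth}, along the plan of \cite{Ma}: obtain strictness from $W$, then smooth. For curves, results of this type are due to Contreras and Iturriaga \cite{CI} and to Bernard \cite{Be2}. We have no invariant manifolds to work with. We use instead a duality argument in the spirit of \cite{Su}, tested on Gaussian measures suggested by the Thom form of \cite{MQ}.

\section{Preliminaries}
\subsection{Some calibrated geometry}\label{sec_prelim}
Fix a metric $g$, and let $G$ be the bundle of unit simple $k$-vectors of $M$. A $k$-form is a function on $G$. Inequalities between such functions are meant at all planes over almost every point. We extend functions on $G$ to simple $k$-vectors by positive homogeneity, so that diffeomorphisms act on them. The $g_W$-norm of $P\in G$ is $1+W$. We write a cycle as $T=\vec T\,\|T\|$, where $\vec T$ is almost everywhere a convex combination of elements of $G$. The letters $c$ and $C$ denote positive constants that may change from line to line.

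Let $\Sigma$ be a closed, connected, oriented $k$-dimensional submanifold. Let $\Gamma\subset G$ be the set of its oriented tangent planes, and $D$ the distance to $\Gamma$ for some Riemannian metric on $G$. A smooth function $f$ on $G$ \emph{vanishes to first order} if $f$ and $df$ vanish along $\Gamma$. Then $|f|\le C\|f\|_{C^2}D^2$.

Let $\Omega_g$ be the pull-back of the volume form of $\Sigma$ by the nearest point projection. It is a closed form near $\Sigma$. If $\Sigma$ is minimal, then $1-\Omega_g$ vanishes to first order. Indeed, it is zero on $\Gamma$ and non-negative over $\Sigma$, so its differential along $\Gamma$ comes from a field of covectors on $M$ along $\Sigma$. The integral over $\Sigma$ of this field against any vector field is the first variation of $\vol-\int\Omega_g$, which is zero.

A smooth closed $k$-form on a tubular neighborhood of $\Sigma$ with zero integral over $\Sigma$ is exact, and its primitive can be chosen to depend linearly and continuously on it. Cutting off primitives, we see that every cohomology class taking the value $\vol(\Sigma)$ on $[\Sigma]$ has a smooth representative equal to $\Omega_g$ near $\Sigma$. The same holds for any other tubular projection.

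\subsection{An estimate}
Let $H$ be an oriented $k$-plane in a Euclidean space, $\tau$ its unit $k$-vector, and $\Omega$ the dual form. Write a $k$-form as $\Xi=\sum\Xi_i$, where $\Xi_i$ has $i$ factors in $(H^\perp)^*$ and $k-i$ factors in $H^*$. The following is classical; part (iii) is the first cousin principle of calibrated geometry.

\begin{lemma}\label{estimate}
For every unit simple $k$-vector $P$:
\begin{enumerate}
\item[(i)] $1-\Omega(P)=\frac12|P-\tau|^2$;
\item[(ii)] $|\Xi_1(P)|\le C|\Xi_1|\,|P-\tau|$, and $|\Xi_i(P)|\le C|\Xi_i|\,|P-\tau|^2$ for $i\ge2$;
\item[(iii)] if $\Xi$ has comass at most one and $\Xi(\tau)=1$, then $\Xi_1=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\Omega(P)=\langle P,\tau\rangle$, whence (i). The tangent space to the Grassmannian at $\tau$ is $\Lambda^{k-1}H\wedge H^\perp$, on which $\Xi_i$ vanishes for $i\ne1$. Taylor's formula gives (ii), and (iii) says that a maximum is a critical point.
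\end{proof}

\subsection{Consequence of the estimate}\label{sec_room}
Let $\Sigma$ and $W$ be as in Theorem \ref{smooth}. Let $\omega$ be a calibration of $\Sigma$ for $g$, and $\omega_0$ a smooth cohomologous form equal to $\Omega_g$ near $\Sigma$. Set
\[
E=1+W-\omega_0 .
\]
This function on $G$ vanishes to first order, and it equals $\frac12|P-\tau|^2$ over $\Sigma$. A closed form $\omega_0+\xi$ is a calibration for $g_W$ exactly when $\xi\le E$.

\begin{lemma}\label{room}
There is a bounded measurable exact form $\alpha$ such that $\alpha\le E-cD^2$.
\end{lemma}
\begin{proof}
The function $E_0=1-\omega_0$ vanishes to first order and equals $\frac12|P-\tau|^2$ over $\Sigma$. Hence $E_0+C_1W\ge c_1D^2$ for some $C_1\ge1$ and $c_1>0$. Near $\Gamma$ this follows from Taylor's formula and Young's inequality. Elsewhere it follows by compactness, since $E_0>0$ off $\Gamma$ wherever $W=0$. Take $\theta=1/C_1$ and $\alpha=(1-\theta)(\omega-\omega_0)$. As $\omega\le1$,
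\[
\alpha\le(1-\theta)E_0=E-(\theta E_0+W)\le E-\theta c_1D^2 .\qedhere
\]
\end{proof}

\section{Discontinuous calibrations}\label{sec_disc}
\subsection{The model}\label{sec_model}
Let $k,m\ge2$. Let $\Sigma$ be a closed, connected, oriented Riemannian $k$-manifold with volume form $\Omega$. Assume that it carries harmonic one-forms $\lambda_1,\lambda_2$ and a closed $(k-2)$-form $\mu$ such that
\[
\int_\Sigma\lambda_1\wedge\lambda_2\wedge\mu=1.
\]
Let $S$ be the round $m$-sphere, $o\in S$, and $\zeta\colon S\setminus\{o\}\to\R^m$ the stereographic projection. We identify $\Sigma$ with $\Sigma\times\{o\}$. The model depends on two further choices.
\begin{itemize}
\item A smooth one-form $\beta$ on $S\setminus\{o\}$ such that $|\beta|\le C\dist(\cdot,o)$ and $\sigma:=d\beta$ is bounded. We put $\sigma(o)=0$.
\item A smooth vector field $Y$ on $S$ which vanishes at $o$, is a positive multiple of $\partial/\partial\zeta_1$ elsewhere, satisfies $|Y|\le1$, and is such that $\eta:=\iota_Y\sigma$ is smooth on $S$.
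\end{itemize}
Such a $Y$ exists for every $\beta$. Take $Y=\sum\epsilon_j\varphi_j\,\partial/\partial\zeta_1$, where $(\varphi_j)$ is a locally finite partition of unity on $\R^m$ with compact supports, and the $\epsilon_j>0$ are so small that the series for $Y$ and $\eta$ converge in $C^\infty(S)$. Every orbit of $Y$ tends to $o$ in both time directions.

Define a vector field $Z$ on $\Sigma$ by $\iota_Z\Omega=\lambda_1\wedge\mu$. Then $\lambda_1(Z)=0$ and $\eta(Y)=0$. So the endomorphism
\[
A(u,w)=\bigl(u+\eta(w)Z,\;w+\lambda_1(u)Y\bigr)
\]
of $T\Sigma\oplus TS$ is invertible, its inverse being obtained by changing both signs. We define a smooth metric and a bounded form on $\Sigma\times S$ by
\begin{equation}\label{model}
|(u,w)|_g^2=|u-\eta(w)Z|^2+|w-\lambda_1(u)Y|^2,\qquad \omega=\Omega+\sigma\wedge\mu .
\end{equation}
Thus $A$ is an isometry from the product metric to $g$. Let $\cH=A(T\Sigma)$, and let $\tau$ be its positive unit $k$-vector. We have
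\[
A^*\Omega=\Omega+\eta\wedge\lambda_1\wedge\mu,\qquad A^*\sigma=\sigma+\lambda_1\wedge\eta,\qquad A^*\mu=\mu+\eta\wedge\iota_Z\mu,
\]
and therefore
\[
A^*\omega=\Omega+\sigma\wedge(\mu+\eta\wedge\iota_Z\mu).
\]
The last term has at least two factors in $T^*S$. From now on we assume that $\sup|\sigma|$ is small, in terms of $\Sigma,\lambda_1,\mu$ and $m$ only. Then Lemma \ref{estimate} shows that \emph{at every point, $\omega$ has comass one for $g$ and takes the value one only on $\tau$}.

Let $\psi_r$ be a cut-off function on $S$ which vanishes within distance $r$ of $o$, equals one beyond distance $2r$, and satisfies $|d\psi_r|\le C/r$. The smooth exact forms $d(\psi_r\beta)\wedge\mu$ are uniformly bounded, and converge everywhere to $\sigma\wedge\mu$ as $r\to0$. Hence $\omega$ is closed and cohomologous to $\Omega$, so it calibrates $\Sigma$. For the same reason, every cycle $T$ satisfies
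\begin{equation}\label{stokes}
\int(\sigma\wedge\mu)(\vec T)\,d\|T\|=0 .
\end{equation}

\subsection{Calibrated cycles}
\begin{lemma}\label{cycles}
A cycle $T$ in $\Sigma\times S$ with $\vec T=\tau$ almost everywhere is a multiple of $\Sigma$.
\end{lemma}
\begin{proof}
The projection of $T$ to $\Sigma$ is a cycle of top dimension, hence a multiple of $\Sigma$. Since $\Omega(\tau)=1$, the measure $\|T\|$ projects to a multiple of the volume of $\Sigma$. A nonzero harmonic one-form vanishes only on a null set, so $|\lambda_1|>0$ holds $\|T\|$-almost everywhere.

For $f\in C^\infty(S)$ the form $df\wedge\star\lambda_1$ is exact, and its value on $\tau$ is $(Yf)|\lambda_1|^2$. Therefore the projection to $S$ of the finite measure $|\lambda_1|^2\|T\|$ is invariant under the flow of $Y$. By the Poincar\'e recurrence theorem it is concentrated at $o$. So $\|T\|$ is carried by $\Sigma$, where it is a multiple of the volume.
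\end{proof}

\subsection{Rigidity}
Let $(\Pi,U)$ be either $(S,S)$ or
\begin{equation}\label{petal}
\Pi=\{\zeta_m\ge3\}\cup\{o\},\qquad U=\{|\zeta|>2\}\cup\{o\}.
\end{equation}
In both cases $U$ is open and simply connected, and $\Pi\subset U$ is a compact union of orbits of $Y$. We shall use twice the following fact.

\smallskip
$(*)$ \emph{If $\gamma$ is a bounded closed one-form on $U$ and $\gamma(Y)\le0$ almost everywhere on $\Pi$, then $\gamma=0$ almost everywhere on $\Pi$.}
\smallskip

Indeed $\gamma=df$ with $f$ locally Lipschitz. Along almost every line in $\Pi$ parallel to the $\zeta_1$-axis, $f$ is non-increasing and tends to $f(o)$ at both ends. So $f$ is constant on $\Pi$.

To a bounded $k$-form $\xi$ on $\Sigma\times U$ we attach bounded forms on $U$ of degrees $0,1,1,2$:
\begin{gather*}
I_0\xi=\int\xi,\qquad I_i\xi\,(w)=\int\lambda_i\wedge\iota_w\xi\quad(i=1,2),\\
I\xi\,(w,w')=\int\lambda_1\wedge\lambda_2\wedge\iota_{w'}\iota_w\xi .
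\end{gather*}
Here $w,w'\in T_yU$ and the integrals are over $\Sigma\times\{y\}$. Up to sign these are fibre integrals, so they are closed when $\xi$ is closed. In that case $I_0\xi$ is the constant $\langle[\xi],[\Sigma]\rangle$. Note that $I\omega=\sigma$.

\begin{proposition}\label{rigid}
Let $\omega'$ be a bounded closed $k$-form on $\Sigma\times U$ with $\langle[\omega'],[\Sigma]\rangle=\vol(\Sigma)$, whose $g$-comass is at most one almost everywhere on $\Sigma\times\Pi$. Then $I\omega'=\sigma$ almost everywhere on $\Pi$.
\end{proposition}
\begin{proof}
Put $\xi=\omega'-\omega$, so that $I_0\xi=0$. Let $Lu=u+\lambda_1(u)Y$ be the lift of $T\Sigma$ to $\cH$. For any form $\kappa$ we have, on each slice $\Sigma\times\{y\}$,
\begin{equation}\label{lift}
L^*\kappa=\kappa+\lambda_1\wedge\iota_Y\kappa .
\end{equation}
In particular $\int_\Sigma L^*\xi=I_1\xi\,(Y)$. On $\Sigma\times\Pi$ we have $\omega'(\tau)\le1=\omega(\tau)$, that is, $L^*\xi\le0$. By $(*)$, $I_1\xi=0$ on $\Pi$. Hence $L^*\xi=0$ almost everywhere on $\Sigma\times\Pi$.

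So both $\omega$ and $\omega'$ attain their comass on $\tau$ there. By Lemma \ref{estimate}(iii),
\begin{equation}\label{cousin}
L^*(\iota_X\xi)=0\quad\text{for every tangent vector }X.
\end{equation}
Take $X=w\in T_yU$, apply (\ref{lift}), multiply on the left by $\lambda_2$, and integrate over $\Sigma$. We get
\[
I_2\xi\,(w)=I\xi\,(w,Y)\quad\text{on }\Pi .
\]
For $w=Y$ the right-hand side is zero, so $I_2\xi=0$ on $\Pi$ by $(*)$. Hence $\iota_YI\xi=0$ on $\Pi$.

Since $I\xi$ is closed, its coefficients in the coordinates $\zeta$ are therefore independent of $\zeta_1$ in the interior of $\Pi$. They are $O(|\zeta|^{-4})$, because $I\xi$ is bounded for the round metric. So they vanish.
\end{proof}

\subsection{Proof of Theorem \ref{analytic}}
Take $m=n-k$, $\Sigma=\R^k/\Z^k$, $\lambda_i=dx_i$ and $\mu=dx_3\wedge\dots\wedge dx_k$ (so $\mu=1$ if $k=2$). Let $S\subset\R^{m+1}$ be the unit sphere, $o=(0,\dots,0,1)$, and $\rho=1-y_{m+1}$, so that $\zeta_i=y_i/\rho$. For small $\epsilon>0$ put
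\[
\beta=\epsilon\,\frac{y_1^3}{\rho}\,dy_2,\qquad Y=\epsilon\rho^2\frac{\partial}{\partial\zeta_1}.
\]
Since $y_1^2\le2\rho$ and $|d\rho|^2\le2\rho$, we have $|\beta|\le2\epsilon|y_1|$ and $|\sigma|\le C\epsilon$. The field $\partial/\partial\zeta_1$ extends to a conformal vector field of $S$, and $\rho^2\sigma$ is analytic on $S$. So $Y$ and $\eta$ are analytic, and so is the metric (\ref{model}). It tends to the product metric as $\epsilon\to0$. Both $Y$ and $\eta$ vanish at $o$ together with their first derivatives, so $\Sigma$ is totally geodesic.

The form $\omega$ calibrates $\Sigma$. If $T$ is a minimizing cycle homologous to $\Sigma$, then (\ref{stokes}) gives $\int\omega(\vec T)\,d\|T\|=\vol(\Sigma)=\Mass(T)$. So $\vec T=\tau$, and $T=\Sigma$ by Lemma \ref{cycles}.

The form $\sigma$ has no limit at $o$. It vanishes where $y_1=0$. On the circle $y_2=\dots=y_m=0$ we have $y_1^3/\rho=y_1(1+y_{m+1})$, so in the chart $(y_1,\dots,y_m)$ the coefficient of $dy_1\wedge dy_2$ tends to $2\epsilon$ along this circle. If $\omega'$ were a continuous calibration of $\Sigma$, then $I\omega'$ would be continuous, and equal to $\sigma$ by Proposition \ref{rigid} with $\Pi=S$. This is impossible.

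Finally let $n=4$, let $\omega'$ be any calibration of $\Sigma$, and put $\xi=\omega'-\omega$. As $k=2$, equation (\ref{cousin}) says that $\cH$ lies in the kernel of $\xi$. So the flow of $\partial/\partial x_1+Y$ preserves the closed form $\xi$. It also preserves $\Omega$. Hence $|\Omega\wedge\xi|$ is a finite, absolutely continuous invariant measure. By recurrence it is carried by $\Sigma$, so it is zero. Thus $\xi$ also vanishes on the planes $TS$, and $\xi=0$. \qed

\subsection{Proof of Theorem \ref{wild}}
Start from a framed representative of $h$. Add to it a small framed torus $\T^k$ lying in a ball, and join all the components by framed tubes, which is possible since $m=n-k\ge2$. We obtain a connected submanifold $\Sigma$ in the class $h$, with trivial normal bundle and with a map of degree one onto $\T^k$. For any metric on $\Sigma$, forms $\lambda_1,\lambda_2,\mu$ as in \ref{sec_model} therefore exist. Identify a tubular neighborhood of $\Sigma$ with $\Sigma\times(\{|\zeta|>1\}\cup\{o\})$, and take $\Pi$ and $U$ as in (\ref{petal}).

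Let $(v_1,\dots,v_m)$ be a chart centered at $o$. Choose disjoint closed coordinate balls $B_j$ in the interior of $\Pi$ which converge to $o$. Choose smooth functions $0\le\varphi_j\le1$ supported in $B_j$ and equal to one on the concentric ball $B_j'$ of half the radius. Put
\[
\beta=\epsilon\sum_jN_j^{-1}\varphi_j\sin(N_jv_1)\,dv_2 .
\]
If the $N_j$ are large enough, then $|\beta|\le C\dist(\cdot,o)$ and $|\sigma|\le C\epsilon$. Fix $\epsilon$ small, choose $Y$, and let $g_0$ be a metric on $M$ equal to (\ref{model}) on $\Sigma\times U$. Since $h$ is not torsion, there is a smooth closed form $\omega_0$ on $M$ equal to $\Omega$ on $\Sigma\times U$. Put $\omega=\omega_0+\sigma\wedge\mu$.

Let $W\ge0$ be a smooth function which vanishes exactly on $\Sigma\times\Pi$, and is larger than the $g_0$-comass of $\omega$ outside $\Sigma\times U$. For the metric $(1+W)^{2/k}g_0$ the form $\omega$ calibrates $\Sigma$, and its comass is less than one off $\Sigma\times\Pi$. By (\ref{stokes}), a minimizing cycle homologous to $\Sigma$ is carried by $\Sigma\times\Pi$ and satisfies $\vec T=\tau$. It equals $\Sigma$ by Lemma \ref{cycles}.

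Let $\omega'$ be any calibration of $\Sigma$, and let $f$ be the coefficient of $dv_1\wedge dv_2$ in $I\omega'$. By Proposition \ref{rigid}, $f=\epsilon\cos(N_jv_1)$ on $B'_j$. Provided the $N_j$ are large, $f$ is not continuous at $o$, and for $t_j=(\pi/N_j,0,\dots,0)$ we have
\[
\int_{B_j'}|f(v+t_j)-f(v)|\,dv\ge c\,\epsilon\,|B_j| .
\]
We may also require $|B_j|N_j^{1/j}\ge j$. Then for no $s\in(0,1)$ is the left-hand side $O(|t_j|^s)$, so $f\notin W^{s,1}$ near $o$. The map $I$ preserves both continuity and the class $W^{s,1}$, and the theorem follows. \qed

\section{Smooth calibrations}\label{sec_smooth}
\subsection{Preliminaries}
We return to the setting of \ref{sec_room}. Most of the work goes into the following statement.

\begin{proposition}\label{strict}
There is a smooth closed $k$-form $\xi$ on $M$ which vanishes on $\Gamma$ and satisfies $\xi\le E-cD^2$.
\end{proposition}

Identify a neighborhood of $\Sigma$ with a neighborhood of the zero section of the normal bundle $N$. We write $(x,v)$ for points of $N$, $\iota_v$ for contraction with the Euler vector field, and $\delta_r$ for multiplication by $r$ in the fibres. The normal connection splits a form as $\xi=\sum\xi_i$, where $\xi_i$ has $i$ vertical factors. Put
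\[
\xi^r=r^{-2}\delta_r^*\xi,\qquad\text{so that}\qquad \xi^r_i(x,v)=r^{i-2}\xi_i(x,rv).
\]

Let $J\to\Sigma$ be the bundle of $1$-jets of sections of $N$. A jet $z$ at $x$ determines a simple $k$-vector, tangent to the graph and projecting onto the unit $k$-vector of $T_x\Sigma$. We denote by $f[z]$ the value of a form, or of a homogeneous function, on this $k$-vector. Small jets parametrize a neighborhood of $\Gamma$, on which $D$ is comparable to $|z|$. We have $\xi^r[z]=r^{-2}\xi[rz]$, and
\[
Q(z)=\lim_{r\to0}r^{-2}E[rz]
\]
is a field of quadratic forms on $J$. Fix sections $s_1,\dots,s_l$ of $N$ whose jets span $J$ at every point.

Fix also finitely many vector fields $X_i$ on $M$ which span the tangent space at every point of $M\setminus\Sigma$, and which near $\Sigma$ are linear, that is, generate automorphisms of the vector bundle $N$. One may take cut-offs of horizontal lifts and of fields of endomorphisms, together with fields supported away from $\Sigma$. Let $\phi_a$ be the time-one map of $\sum a_iX_i$. \emph{Averaging} will mean averaging over $a$, against a smooth probability density supported in a small ball about $0$. This is de Rham's regularization, adapted to $\Sigma$.

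\subsection{Smoothing away from $\Sigma$}
\begin{lemma}\label{away}
There is a bounded closed form $\xi\le E-cD^2$, smooth on $M\setminus\Sigma$, such that $\xi^r$ stays bounded in $C^\infty_{loc}(N\setminus\Sigma)$ as $r\to0$. In particular, near $\Sigma$,
\begin{equation}\label{decay}
|\xi_0|\le C|v|^2,\qquad|\xi_1|\le C|v| .
\end{equation}
\end{lemma}
\begin{proof}
Let $\alpha$ be given by Lemma \ref{room}. We first claim that $\alpha^r$ is bounded in $L^1_{loc}(N)$. Since $\alpha\le E\le CD^2$, the functions $\alpha^r[z]$ are bounded above on compact subsets of $J$, uniformly for small $r$.

For $b\in\R^l$ let $z_b$ be the jet of $\sum b_is_i$, and let $\varphi\ge0$ be a test function on $\R^l$. The integral of the graphs of these sections against $\varphi$ is a closed current, given by a smooth form with compact support. As $\alpha^r$ is exact,
\[
\int_{\R^l}\int_\Sigma\alpha^r[z_b(x)]\,\varphi(b)\,dx\,db=0 .
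\]
Together with the upper bound, this bounds the same integral of $|\alpha^r[z_b(x)]|$. Since $\varphi$ is arbitrary and $b\mapsto z_b(x)$ is onto, $\alpha^r[\,\cdot\,]$ is bounded in $L^1_{loc}(J)$. Over a given point of $N$, $\alpha^r[z]$ is a linear combination of the minors of the derivative part of $z$, and its coefficients are those of $\alpha^r$. The minors are linearly independent functions, so the claim follows.

Now let $\xi$ be the average of the forms $\phi_a^*\alpha$. Choose a smooth function $\Delta$ on $G$, comparable to $D^2$, such that $\alpha\le F:=E-2\Delta$. The maps $\phi_a$ preserve $\Sigma$. So $\phi_a^*F-F$ vanishes to first order, and its $C^2$ norm is $O(|a|)$. It is thus at most $\Delta$ for small $a$, and $\xi\le E-\Delta$.

For small $a$, the map $a\mapsto\phi_a(p)$ is a submersion for every $p\notin\Sigma$. Near $\Sigma$ this reduces to the compact unit sphere bundle, because $\phi_a$ commutes with dilations there. So off $\Sigma$ averaging is an integral operator with a smooth kernel, and $\xi$ is smooth there. Moreover $\xi^r$ is the average of $\alpha^r$ under the corresponding automorphisms of $N$. This operator is continuous from $L^1_{loc}$ to $C^\infty_{loc}$ on $N\setminus\Sigma$, whence the bounds on $\xi^r$. Evaluating them on the unit sphere bundle gives (\ref{decay}).
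\end{proof}

\subsection{A smooth calibration near $\Sigma$}
Let $\cQ$ be the space of smooth closed $k$-forms $q$ on the whole of $N$ with $q^r=q$ for all $r>0$. Such a form is $q_0+q_1+q_2$, with coefficients respectively quadratic, linear and constant in $v$. The function $q[z]$ is a field of quadratic forms on $J$. The form $q$ integrates to zero over the zero section, hence over every section.

For $x\in\Sigma$, let $K_x$ be the set of $k$-forms $\chi$ at $x$ with exactly two vertical factors for which there is a form $\chi'$, with at least three vertical factors, such that $\chi+\chi'\le E$ over $x$. This set is compact and convex, and is the same in all oriented orthonormal frames. It is a neighborhood of $0$ by Lemma \ref{estimate}. (If $k=1$ or $k=n-1$ there are no nonzero $\chi$, and the conditions below involving $K$ are void.)

\begin{lemma}\label{quadratic}
There are $q\in\cQ$ and $\kappa\in(0,1)$ such that $Q-q[\,\cdot\,]$ is positive definite and $q_2(x)\in\kappa K_x$ for all $x\in\Sigma$.
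\end{lemma}
\begin{proof}
\emph{Blow-up.} Let $\xi$ be given by Lemma \ref{away}, and let $\xi^\infty$ be a limit in $C^\infty_{loc}(N\setminus\Sigma)$ of $\xi^r$ along a sequence $r\to0$. It is closed, and $\xi^\infty_i=0$ for $i\ge3$ because $\xi$ is bounded. For some $t\in(0,1)$,
\begin{equation}\label{limit}
\xi^\infty[z]\le Q(z)-t|z|^2,\qquad\xi^\infty_2(x,v)\in(1-t)K_x .
\end{equation}
The first inequality is the limit of $\xi\le E-cD^2$. For the second statement, take a limit value of $\xi(x,rv)$. By (\ref{decay}) it has at least two vertical factors. It is at most $E-cD^2\le(1-t)E$ over $x$, and its part with two vertical factors is $\xi_2^\infty(x,v)$.

The forms $(\xi^\infty)^r$, $0<r<\infty$, are bounded in $C^\infty_{loc}(N\setminus\Sigma)$. So the integral
\begin{equation}\label{radial}
\beta=\int_0^1\delta_r^*(\iota_v\xi^\infty)\,\frac{dr}r
\end{equation}
converges in $C^\infty_{loc}$ and is a primitive of $\xi^\infty$. It has at most one vertical factor and obeys the same scaling bounds. Hence, in a local trivialization, the coefficients of $\beta$ and all their $x$-derivatives are locally Lipschitz in $v$ across the zero section, with polynomial growth.

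\emph{Duality.} Consider the Banach space of continuous pairs $(p,\chi)$, where $p$ is a field of quadratic forms on $J$ and $\chi$ is a section of $\Lambda^{k-2}T^*\Sigma\otimes\Lambda^2N^*$. We view $\cQ$ as a subspace through $q\mapsto(q[\,\cdot\,],q_2)$. For $0<s<1$ let
\[
\cO_s=\{(p,\chi)\colon p\le Q-s|z|^2,\ \chi\in(1-s)K\}.
\]
The union $\cO$ of these sets is open and convex, and each $\cO_s$ is at positive distance from its complement. We must show that $\cQ$ meets $\cO$. If it does not, the Hahn-Banach theorem gives a continuous linear form $\ell$ which vanishes on $\cQ$ and satisfies $\sup_{\cO_{t/2}}\ell<0$.

The bundle automorphisms $\phi_a$ act on pairs, $p$ being regarded as taking values in $k$-forms on $\Sigma$. They preserve $\cQ$, and for small $a$ they send $\cO_t$ into $\cO_{t/2}$. The fields $X_i$ span $T\Sigma$ along $\Sigma$. After averaging we may therefore assume that
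\[
\ell(p,\chi)=\int_\Sigma\langle\cM,p\rangle+\langle\nu,\chi\rangle,\qquad\ell|_{\cQ}=0,\qquad\sup_{\cO_t}\ell<0,
\]
with $\cM$ and $\nu$ smooth. As $\ell$ is bounded above on $\cO_t$, the tensor $\cM$ is positive semi-definite. The linear form $\sum_i\int_\Sigma p(j^1s_i)$ vanishes on $\cQ$ and is bounded above on $\cO_t$. Adding a small positive multiple of it, we may assume that $\cM$ is positive definite.

\emph{The Gaussian test.} Let $z$ be a centered Gaussian vector in $J_x$ with covariance $\cM(x)$, let $v\in N_x$ be its value, and let $\EE$ denote expectation. For a form $\xi'$ with at most two vertical factors put
\[
\ell^\#(\xi')=\int_\Sigma\EE\,\xi'[z]+\langle\nu,\EE\,\xi'_2(x,v)\rangle .
\]
On $\cQ$ we have $\ell^\#=\ell=0$. By (\ref{limit}),
\[
\ell^\#(\xi^\infty)\le\ell\bigl(Q-t|z|^2,\EE\,\xi_2^\infty\bigr)<0 .
\]
We reach a contradiction by showing that $\ell^\#(\xi^\infty)=0$.

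Work in local coordinates $x^i$ on $\Sigma$, and in a local frame of $N$ for which $v$ is a standard Gaussian vector. The derivative part of $z$ can be written $B_iv+w_i$, where the matrices $B_i$ are smooth in $x$ and $w$ is centered and independent of $v$. The forms $\vartheta=dv-\sum B_iv\,dx^i$ define a linear connection on $N$. It does not depend on the choices, since its horizontal jets are the conditional expectations of $z$ given $v$. Write
\[
\beta=b+\sum_a\vartheta^a\wedge b_a ,
\]
where $b$ and $b_a$ involve only the $dx^i$. Then
\begin{align*}
d\beta={}&\sum_idx^i\wedge(\partial_{x^i}+B_iv\cdot\partial_v)b+\sum_a(Rv)^a\wedge b_a\\
&+(\text{terms with exactly one factor }\vartheta)-\sum_{a,e}\vartheta^a\wedge\vartheta^e\wedge\partial_{v_e}b_a ,
\end{align*}
where $R$ is a matrix of two-forms on $\Sigma$. On the jet $z$ the form $\vartheta$ becomes $w$. By independence, the terms with one factor $\vartheta$ have zero expectation. The last sum contributes to both parts of $\ell^\#$ only through $\EE\,\partial_{v_e}b_a$. Gaussian integration by parts gives
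\[
\EE\,\partial_{v_e}b_a=\EE\,v_eb_a,\qquad\EE\,(B_iv\cdot\partial_v)b=\EE\,(B_iv\cdot v-\tr B_i)\,b .
\]
So the integrand of $\ell^\#(d\beta)$ is the exact form $d(\EE\,b)$, plus a pointwise linear function of the moments
\[
\EE\,v_eb_a\qquad\text{and}\qquad\EE\,(v_av_e-\delta_{ae})\,b .
\]
These moments do not change if we replace $b_a$ and $b$ by
\[
\hat b_a=\sum_ev_e\,\EE[v_eb_a],\qquad\hat b=\frac12\sum_{a,e}v_av_e\,\EE[(v_av_e-\delta_{ae})b] .
\]
The form $\hat\beta=\hat b+\sum\vartheta^a\wedge\hat b_a$ is independent of the frame and smooth on $N$, and $d\hat\beta\in\cQ$. Hence $\ell^\#(\xi^\infty)=\ell^\#(d\hat\beta)=0$.
\end{proof}

\subsection{Proof of Proposition \ref{strict}}
Take $q$ and $\kappa$ from Lemma \ref{quadratic}, and let $\kappa<\kappa'<1$. There is a smooth field $\chi'=\sum_{i\ge3}\chi'_i$ along $\Sigma$ such that $q_2+\chi'\le\kappa'E$ over $\Sigma$. Locally this follows from the definition of $K_x$ and Lemma \ref{estimate}, and the local choices are patched by a partition of unity. Extend $\chi'$ to $N$ with coefficients constant along the fibres, and put
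\[
\xi'=q+\sum_{i\ge3}\frac1i\,d(\iota_v\chi'_i).
\]
This form is smooth and closed, and it equals $q_2+\chi'$ at the points of $\Sigma$. The term of index $i$ is multiplied by $r^i$ under $\delta_r^*$, so $\xi'[z]=q[z]+O(|z|^3)$. Thus $E-\xi'$ vanishes to first order, has a positive definite Hessian transversally to $\Gamma$, and is positive on all other planes over $\Sigma$. By compactness, $\xi'\le E-cD^2$ over some tube $V=\{|v|<r_0\}$.

It remains to glue $\xi'$ to the form $\xi$ of Lemma \ref{away}. Formula (\ref{radial}), applied to $\xi'-\xi$, gives a smooth primitive $\gamma$ of $\xi'-\xi$ on $V\setminus\Sigma$. Both $\xi$ and $\xi'$ are bounded and satisfy (\ref{decay}), so
\[
|\gamma_0|\le C|v|^2,\qquad|\gamma|\le C|v| .
\]
Given $\epsilon>0$, choose a smooth function $\psi$ of $|v|$, with values in $[0,1]$, equal to one near $\Sigma$, compactly supported in $V$, and such that $|\psi'(r)|\le\epsilon/r$. This is possible because $\int_0^{r_0}dr/r$ diverges. The form
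\[
\xi''=\xi+d(\psi\gamma)=(1-\psi)\xi+\psi\xi'+d\psi\wedge\gamma
\]
equals $\xi'$ near $\Sigma$. It is therefore smooth and closed on $M$, and it vanishes on $\Gamma$.

Since $d\psi$ is vertical, $d\psi\wedge\gamma$ has no purely horizontal part. Its part with one vertical factor is $O(\epsilon|v|)$, and its other parts are $O(\epsilon)$. For a plane $P$ over $(x,v)$, both $|v|$ and the distance from $P$ to the horizontal plane are $O(D(P))$. So Lemma \ref{estimate}(ii) gives $|d\psi\wedge\gamma|\le C\epsilon D^2$, with $C$ independent of $\epsilon$. For small $\epsilon$ we obtain $\xi''\le E-cD^2$. \qed

\subsection{Proof of Theorem \ref{smooth}}
Let $\omega=\omega_0+\xi$, with $\xi$ from Proposition \ref{strict}. The function $F(P)=|P|_{g_W}-\omega(P)$ vanishes on $\Gamma$, and $F\ge cD^2$. So $\omega$ is a smooth calibration of $\Sigma$ for $g_W$.

For a section $s$ of $N$, the $g_W$-volume of the graph of $rs$ exceeds that of $\Sigma$ by the integral of $F$ over the graph. For small $r$ this is at least $cr^2\|s\|_{L^2}^2$. Hence the Jacobi operator of $\Sigma$ is invertible. By the implicit function theorem and elliptic regularity, every metric $g'$ near $g_W$ has a minimal submanifold which tends smoothly to $\Sigma$ as $g'\to g_W$. After pulling back $g'$ by a diffeomorphism close to the identity, we may assume that this submanifold is $\Sigma$.

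Put $t=\vol_{g'}(\Sigma)/\vol_{g_W}(\Sigma)$. On a fixed tubular neighborhood, $\Omega_{g'}-t\,\Omega_{g_W}$ is closed and small, and its integral over $\Sigma$ is zero. By \ref{sec_prelim} it has a small primitive $\gamma$. Let $\varphi$ be a fixed cut-off function equal to one near $\Sigma$, and set
\[
\omega'=t\,\omega+d(\varphi\gamma),\qquad F'(P)=|P|_{g'}-\omega'(P).
\]
Near $\Sigma$ we have
\[
F'=\bigl(|\cdot|_{g'}-\Omega_{g'}\bigr)-t\bigl(|\cdot|_{g_W}-\Omega_{g_W}\bigr)+tF .
\]
All three terms vanish to first order, since $\Sigma$ is minimal for both metrics. As $F'-F$ is small in $C^2$, it follows that $F'\ge cD^2$. So $\omega'$ is a smooth calibration of $\Sigma$ for $g'$. It calibrates every minimizing cycle in the class, and such a cycle must be carried by $\Sigma$. By the constancy theorem it is $\Sigma$. \qed

\subsection{Proof of the corollaries}
For $h\in H_k(M,\Z)$, let $\mathcal U_h$ be the interior of the set of metrics for which some smooth form calibrates the minimizing cycles in the real class of $h$. The complement of the boundary of $\mathcal U_h$ is open and dense. Let $g$ lie in this complement for all $k$ and $h$; this is a residual condition. Suppose that a closed, connected, oriented submanifold $\Sigma$ of dimension $0<k<n$ is calibrated for $g$. Theorem \ref{smooth}, applied with $\epsilon W$ for $\epsilon\to0$, shows that $g$ is in the closure of $\mathcal U_{[\Sigma]}$. Hence $g\in\mathcal U_{[\Sigma]}$. The cases $k=0$ and $k=n$ are trivial, so this proves Corollary \ref{generic}.

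For Corollary \ref{delellis}, let $\Sigma$ be a connected representative of $h$. By Theorem \ref{smooth} it suffices to find one metric for which $\Sigma$ is calibrated. Such a metric exists by \cite{Z1}, and we recall why. Choose a metric for which a tubular projection onto $\Sigma$ is a Riemannian submersion near $\Sigma$. The pull-back of the volume form of $\Sigma$ has comass one there. As $h$ is not torsion, it agrees near $\Sigma$ with a smooth closed form on $M$. This form becomes a calibration once the metric is multiplied by a large factor away from $\Sigma$. \qed

{\small
\begin{thebibliography}{99}
\bibitem[Ba1]{Ba1} A. Backus, \emph{An $\infty$-Laplacian for differential forms, and calibrated laminations}, arXiv:2404.02215.
\bibitem[Ba2]{Ba2} A. Backus, \emph{The canonical lamination calibrated by a cohomology class}, arXiv:2412.00255.
\bibitem[BC]{BC} V. Bangert, X. Cui, \emph{Calibrations and laminations}, Math. Proc. Cambridge Philos. Soc. 162 (2017).
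\bibitem[Be1]{Be1} P. Bernard, \emph{Existence of $C^{1,1}$ critical sub-solutions of the Hamilton-Jacobi equation on compact manifolds}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).
\bibitem[Be2]{Be2} P. Bernard, \emph{Smooth critical sub-solutions of the Hamilton-Jacobi equation}, Math. Res. Lett. 14 (2007).
\bibitem[CI]{CI} G. Contreras, R. Iturriaga, \emph{Convex Hamiltonians without conjugate points}, Ergodic Theory Dynam. Systems 19 (1999).
\bibitem[FS]{FS} A. Fathi, A. Siconolfi, \emph{Existence of $C^1$ critical subsolutions of the Hamilton-Jacobi equation}, Invent. Math. 155 (2004).
\bibitem[Fe]{Fe} H. Federer, \emph{Real flat chains, cochains and variational problems}, Indiana Univ. Math. J. 24 (1974).
\bibitem[FH]{FH} M. Freedman, M. Headrick, \emph{Bit threads and holographic entanglement}, arXiv:1604.00354.
\bibitem[HL]{HL} R. Harvey, H. B. Lawson, \emph{Calibrated geometries}, Acta Math. 148 (1982).
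\bibitem[Li]{Li} Z. Liu, \emph{Homologically area-minimizing surfaces that cannot be calibrated}, arXiv:2310.19860.
\bibitem[Mn]{Mn} R. Ma\~n\'e, \emph{On the minimizing measures of Lagrangian dynamical systems}, Nonlinearity 5 (1992).
\bibitem[Ma]{Ma} D. Massart, \emph{Subsolutions of time-periodic Hamilton-Jacobi equations}, Ergodic Theory Dynam. Systems 27 (2007).
\bibitem[MQ]{MQ} V. Mathai, D. Quillen, \emph{Superconnections, Thom classes, and equivariant differential forms}, Topology 25 (1986).
\bibitem[Su]{Su} D. Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976).
\bibitem[Th]{Th} R. Thom, \emph{Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables}, Comment. Math. Helv. 28 (1954).
\bibitem[Z1]{Z1} Y. Zhang, \emph{On extending calibration pairs}, Adv. Math. 308 (2017).
\bibitem[Z2]{Z2} Y. Zhang, \emph{Detect duality obstruction of calibrations in smooth category}, arXiv:2512.04789.
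\bibitem[Z3]{Z3} Y. Zhang, \emph{Cones over minimal products cannot be calibrated by smooth calibrations}, arXiv:2604.16169.
\end{thebibliography}
}

\end{document}
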